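\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\Ch}{\widehat{\mathbf C}}
\newcommand{\T}{\mathbf T}
\newcommand{\NN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Most rational maps of large degree are matings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rational map of degree $d$, chosen at random for the Fubini--Study volume, is the conformal mating of two polynomials with probability tending to one as $d\to\infty$. No iterate is taken. The two polynomials have dendrite Julia sets, and the rational map has an invariant Peano curve.
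\end{abstract}

\maketitle

\section{Introduction}

Douady and Hubbard invented matings \cite{Do} in the hope of describing rational maps of degree $d$ by pairs of polynomials of degree $d$. The count is right: each polynomial has $d-1$ finite critical points, and the rational map has $2d-2$. One wants to know which pairs can be mated, and which rational maps arise in this way (see \cite{Q,Me3}). This paper is about the second problem.

The known answers concern special maps. The theorem of Rees, Shishikura and Tan Lei \cite{Shi,TL2} lists the postcritically finite quadratic pairs that can be mated. Tan Lei \cite{TL} showed that postcritically finite cubic Newton maps are matings or captures. Beyond the postcritically finite and hyperbolic cases there are the Siegel matings of Yampolsky and Zakeri \cite{YZ}, the matings with the basilica of Aspenberg and Yampolsky \cite{AY}, and the work of Aspenberg and Roesch \cite{AR}, which is our starting point. By comparing itineraries in three dynamical planes, they prove that a large class of cubic Newton maps with an infinite critical orbit are matings.

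In arbitrary degree, the result closest to ours is the following \cite{Me1,Me2}.

\begin{thm}[Meyer]
If a postcritically finite rational map has the whole sphere as its Julia set, then all its sufficiently high iterates are matings.
\end{thm}

Such maps form a set of measure zero, and so do iterates. This leaves open how far the original hope goes.

\begin{question}
How much of the space of rational maps of degree $d$ consists of matings?
\end{question}

Hyperbolic matings fill open sets. So do non-matings, in every degree, since the Julia set of a mating is connected. We show that in large degree the matings occupy nearly all of the space.

\subsection{Definition of mating}
Put $\T=\mathbf R/\mathbf Z$. Let $p_1,p_2$ be monic polynomials of degree $d$ whose filled Julia sets $K_1,K_2$ are connected and locally connected. Let $\ell_j(t)$ be the landing point of the external ray of $p_j$ with angle $t\in\T$. The \emph{ray equivalence} $\sim_r$ is the smallest equivalence relation on $K_1\sqcup K_2$ for which $\ell_1(t)\sim_r\ell_2(-t)$ for all $t$. No closure is taken. We use the same notion of mating as \cite{YZ,AR}.

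\begin{dfn}\label{d:mating}
A rational map $f$ is a \emph{conformal mating} of $p_1$ and $p_2$ if there are continuous maps $\phi_j:K_j\to\Ch$, conformal on the interior of $K_j$, whose images cover $\Ch$, and such that $\phi_j\circ p_j=f\circ\phi_j$ and
\[
\phi_i(z)=\phi_j(w)\iff z\sim_r w\qquad(z\in K_i,\ w\in K_j).
\]
\end{dfn}

\subsection{Statement of results}
Let $a_k,b_k$ be independent standard complex Gaussian variables, and put
\[
P(z)=\sum_{k=0}^d a_k\binom dk^{1/2}z^k,\qquad Q(z)=\sum_{k=0}^d b_k\binom dk^{1/2}z^k,\qquad f=P/Q .
\]
The law of $f$ is the normalized Fubini--Study volume on the space $\mathrm{Rat}_d\subset\mathbf P^{2d+1}$. It is invariant under composition with rotations of the sphere, on either side.

\begin{thm}\label{main}
There are $\beta>0$ and $d_0$ such that for $d\ge d_0$, with probability at least $1-d^{-\beta}$, the map $f$ is a conformal mating of two polynomials of degree $d$. Moreover, on this event the Julia sets of the two polynomials are dendrites, every critical orbit of $f$ is dense in $\Ch$, and there is a H\"older continuous surjection $\gamma:\T\to\Ch$ with $f(\gamma(t))=\gamma(dt)$.
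\end{thm}

The value of $d_0$ given by the proof is very large. The theorem says nothing about a prescribed family of measure zero, such as the Newton maps.

Following Meyer, we draw a Jordan curve through the critical values. Its preimage is a checkerboard, and a spanning tree of the white tiles turns this preimage into a single curve again. The problem is to make the new curve isotopic to the old one relative to the postcritical set. For a high iterate of a postcritically finite map there is much room, because the tiles are tiny compared with the distances between postcritical points. Here there is none: the critical values are as densely packed as the tiles, and the postcritical set is dense.

We therefore prescribe only the large-scale shape of the spanning tree, which follows the meridians, and we iterate the pullback of curves. The key point is Proposition~\ref{p:stable}: this iteration forgets its initial condition. A lasting discrepancy between two iterations would force a long chain of coincidences among the critical orbits, and a typical map has no such chain.

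Section~\ref{s:dyn} studies the geometry of a random map and the first iterates of its critical points. We use the almost independence of a Gaussian analytic function at distant places, as in \cite{NSV}, and the shadows of Przytycki and Rohde \cite{PR}. Section~\ref{s:par} controls all later iterates by a parameter exclusion in the tradition of \cite{Re,BC,As}. Section~\ref{s:semi} constructs $\gamma$. Section~\ref{s:ray} identifies its fibers by means of itineraries, in the spirit of \cite{AR}, and obtains the polynomials from theorems of Kiwi and of Kozlovski and van Strien.

\section{The dynamical plane}\label{s:dyn}

\subsection{Preliminaries}
We use the round metric of curvature one. We write $|x-y|$ for the distance, $B(z,r)$ for discs, and $|Df|$ for the norm of the derivative. An event holds \emph{with high probability} if it fails with probability at most $d^{-\beta}$, for some $\beta>0$ and all large $d$. There are three scales:
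\[
\eta=d^{-1/5},\qquad \rho=d^{\ep-1/2},\qquad \tau=d^{2\ep-1/2}.
\]
All named constants are absolute, except an integer $N_0$ and the number $\ep$. We first take $N_0$ larger than finitely many absolute constants that appear below, then $\ep>0$ small in terms of $N_0$, and then $d$ large. The letter $C$ denotes constants independent of $d$. In an exponent $C$ is absolute, except in the proof of Lemma~\ref{l:chain}, where it may depend on $N_0$.

Fix two antipodal points, the north and south poles. A \emph{meridian} is a closed half great circle joining them. A \emph{$\lambda$-lane} is the open $\lambda\eta$-neighborhood of a meridian. Two points are \emph{$\lambda$-aligned} if some $\lambda$-lane contains both. We omit $\lambda$ when it is $1$. Elementary spherical geometry gives the following.
\begin{equation}\label{e:axis}
\parbox{0.85\textwidth}{If the poles are chosen uniformly at random, two given points at distance at least $d^{-1/10}$ are $100$-aligned with probability $O(d^{-1/10})$.}
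\end{equation}

\begin{dfn}
The set $\NN(\lambda)$ consists of the points $z$ such that $B(z,\lambda\tau)$ contains either a critical point $c$ with $f(c)$ and $f(z)$ $\lambda$-aligned, or two distinct critical points whose values are $\lambda$-aligned. The set $\NN_0(\lambda)$ is defined in the same way, with ``at distance at most $\lambda d^{-1/10}$'' in place of ``$\lambda$-aligned''. We put $\NN=\NN(1)$ and $\NN_0=\NN_0(1)$.

A critical point is a \emph{twin} if there is another critical point within $2\rho$ of it whose value is aligned with its own.
\end{dfn}

Note that $\NN_0(\lambda)$ does not change when $f$ is postcomposed with a rotation. The next lemma is an instance of Carleman's isoperimetric method. We apply it, in a chart, to small spherical domains.

\begin{lem}\label{l:area}
Let $g:V\to B$ be a proper holomorphic map of degree at most $q$ from a bounded plane domain onto a disc. Let $B'$ be the concentric disc of half the radius. For every Borel set $E\subset B'$,
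\[
\area g^{-1}(E)\le C_q\,(\area E/\area B)^{1/q}\,\area V .
\]
Every component of $g^{-1}(B')$ has diameter at most $C_q(\area V)^{1/2}$.
\end{lem}

\begin{proof}
Let $B$ be the unit disc and let $y\in B'$. Let $a(r)$ be the area of $g^{-1}(B(y,r))$ and $l(r)$ the length of its boundary. The isoperimetric and Cauchy--Schwarz inequalities give
\[
4\pi a(r)\le l(r)^2\le 2\pi qr\,a'(r).
\]
Hence $a(r)\le(2r)^{2/q}\area V$ for $r\le1/2$. The function $J(y)=\sum_{g(x)=y}|g'(x)|^{-2}$ is subharmonic away from the critical values, of which there are at most $2q$. So $J(y)\le C\delta^{2/q-2}\area V$, where $\delta$ is the smaller of $1/2$ and the distance from $y$ to the critical values. Integrate this over $E$. For the last claim take $y=0$ and choose $r\in(1/2,1)$ with $l(r)^2\le4\pi q\area V$.
\end{proof}

\subsection{Geometry of a random map}
Put $\|(P,Q)\|=(|P|^2+|Q|^2)^{1/2}(1+|z|^2)^{-d/2}$. The \emph{chart} at a point is obtained by rotating the point to $0$ and setting $\zeta=\sqrt d\,z$. In a chart, the Taylor coefficients of $P$ and $Q$ of bounded order are independent Gaussians with variances comparable to $1$. Let $W=P'Q-PQ'$, the derivatives being taken in $\zeta$.

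\begin{lem}\label{l:geom}
There is a constant $\nu$ such that the following hold with probability at least $1-d^{-1/2}$.
\begin{enumerate}
\item[(a)] $d^{-1}\le\|(P,Q)\|\le\log d$, and $|W|+|W'|\ge d^{-1}$ at the center of every chart.
\item[(b)] Every component of the preimage of a disc of radius at most $d^{-1/20}$ has diameter at most $d^{-1/2}$, and $f$ has degree at most $\nu$ on it.
\item[(c)] A path whose image has length at most $10$ has diameter at most $\rho$.
\item[(d)] A disc of radius $\tau$ contains at most $d^{5\ep}$ critical points.
\end{enumerate}
\end{lem}

\begin{proof}
The supremum of $|(P,Q)|$ on $|\zeta|\le10$ has Gaussian tails. This gives the upper bound in (a), and we work under this bound. All derivatives of bounded order are then $O(M)$, where $M=\log d$.

At the center of a chart, $|(P,Q)|\le h$ has probability $O(h^4)$. Given $(P,Q)(0)$, the variables $W(0)$ and $W'(0)$ are independent Gaussians of variance comparable to $|(P,Q)(0)|^2$. So $|W|+|W'|\le h$ has probability $O(h^4\log(1/h))$. Let $d^{-1}\le h\le1/2$. A net of mesh $h/M^2$ shows that
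\begin{equation}\label{e:jet}
\text{one of these inequalities holds somewhere in $|\zeta|\le1$ with probability at most }h^2M^C.
\end{equation}
Taking $h=1/d$ gives (a). Then Jensen's formula bounds the number of zeros of $W$ in $|\zeta|\le1$ by $O(\log d)$, which gives (d).

For a unit vector $a\in\C^2$ put $F_a=a_1P+a_2Q$. Fix an integer $k\ge10$ and put $s=d^{-2/k^2}$. If $|F_a|\le Cs^k$ on $|\zeta|\le s$, then its $j$-th coefficient is $O(s^{k-j})$ for all $j<k$. This has probability $O(s^{k(k+1)})$. Take a net of $O(ds^{-2})$ centers, and a net of $O(M^2s^{-2k})$ vectors $a$ modulo phase. Outside an event of probability $O(d^{-2/3})$, we obtain
\[
\max_{|\zeta|\le2s}|F_a|\ge s^k\quad\text{in every chart and for every }a.
\]
By the Schwarz lemma, $F_a$ then has at most $k$ zeros in $|\zeta|\le2s$.

Let $X$ be a continuum through $\zeta=0$ of diameter at least $s$ in the chart, and choose $a$ with $F_a(0)=0$. Then $|F_a|\le CM\diam f(X)$ on the part of $X$ in $|\zeta|\le1$. The two-constants theorem in $|\zeta|<4s$ gives $s^k\le CM(\diam f(X))^\theta$ with an absolute $\theta>0$. Thus $\diam f(X)\ge d^{-C/k}$.

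A large absolute $k$ gives (b). For (c) use a second value of $k$, with $C/k\le\ep/2$. A path of diameter more than $\rho$ contains $\lfloor d^\ep\rfloor$ successive subpaths of diameter at least $d^{-1/2}$, and the image of each has length at least $d^{-\ep/2}$.
\end{proof}

We record some consequences. By (a), we have $|Df|\le d^2$, the derivatives of $f$ of order at most three are at most $d^C$, and $|f''|\ge d^{-C}$ at the critical points. So each critical point is simple and is the center of a disc of radius $d^{-C}$ on which $f$ is a nondegenerate fold. A point at distance at least $d^{-3}$ from the critical set is the center of a disc of radius $d^{-C}$ on which $f$ is univalent with $|Df|\ge d^{-C}$. A perturbation of $(P,Q)$ of size $h\le d^{-C}$ on a region moves $f$ and its critical points there by at most $d^Ch$.

Next, cover the sphere with bounded overlap by discs of radius $d^{-1/20}$, and apply Lemma~\ref{l:area} to the components of their preimages. By (b):
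\begin{equation}\label{e:thin}
\parbox{0.85\textwidth}{If $\area E\le d^{-1/6}$, then $f^{-1}(E)$ occupies at most a fraction $d^{-1/(20\nu)}$ of any disc of radius at least $\tau$.}
\end{equation}

\subsubsection*{Local models}
Write $(P,Q)$ as the suitably normalized Bergman projection of a $\C^2$-valued white noise on the sphere. The \emph{model} of $f$ on a disc $B$ is the rational map obtained by keeping only the noise in $B$. Models on disjoint discs are independent, and the law of each is invariant under postcomposition with rotations.

The normalized kernel has modulus $\cos^d(|z-w|/2)\le e^{-d|z-w|^2/8}$. Consider any family of polynomially many discs of radius at least $\rho$. For every $L$, outside an event of probability $d^{-L}$, each of the corresponding pairs is within $d^{-L}$ of $(P,Q)$ on the concentric disc of half the radius. By the stability just noted, critical points and orbit segments of bounded length for $f$ are then reproduced by the models, up to an error smaller than any power of $d$.

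When we estimate probabilities with models, these errors are absorbed by doubling the thresholds in the events. We count only those outcomes in which the models obey, up to a constant factor, Lemma~\ref{l:geom}(d) and the bound \eqref{e:thin} for annuli of width at least $\tau$.

\begin{lem}\label{l:rare}
There are constants $\beta_0\in(0,1/20)$ and $\nu_0$ with the following properties.
\begin{enumerate}
\item[(a)] A given point belongs to $\NN(100)\cup\NN_0(100)$ with probability at most $d^{-\beta_0}$.
\item[(b)] With high probability, $\NN(10)$ occupies at most a fraction $d^{-\beta_0/2}$ of every disc of radius $\eta$.
\item[(c)] With high probability, the twins in any disc of radius $\tau$ can be covered by $\nu_0$ discs of radius $100\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By invariance under postcomposition, \eqref{e:axis} and Lemma~\ref{l:geom}(d), it suffices to treat $\NN_0(100)$. By invariance under precomposition we may average over a disc of radius $\tau$. The first alternative in the definition requires $f(z)$ to lie in a set of area $d^{C\ep-1/5}$, so \eqref{e:thin} applies.

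For the second alternative put $s=d^{-1/10}$ and $h=s^{1/24}$. Let $c,c'$ be the two critical points. If $|c-c'|\le hd^{-1/2}$, then $|W|+|W'|=O(hM^2)$ at $c$. By \eqref{e:jet} this has probability at most $h^2d^{C\ep}$.

Otherwise choose $a$ so that $F_a$ has a double zero at $c$. Since $f(c')$ is within $O(s)$ of $f(c)$, the $1$-jets of $F_a$ at both points are $O(sM)$. This remains true when $c,c',a$ are rounded to nets of mesh $s$, measured in the charts for $c$ and $c'$. There are at most $s^{-6}d^{C\ep}$ rounded triples. By Hermite interpolation with cubic polynomials in the two charts, the two jets can be prescribed by a polynomial whose norm in the Gaussian Hilbert space is $O(h^{-3})$. So their joint density on $\C^4$ is $O(h^{-24})$. The total probability is at most $s^{-6}(sM)^8h^{-24}d^{C\ep}\le s\,d^{C\ep}$. This proves (a). We also take $\beta_0\le1/(20\nu)$.

(b) Divide the sphere into cells of diameter at most $\tau$ and area comparable to $\tau^2$. In each cell, compute the area of $\NN(20)$ with the model on a disc of radius $100\tau$. The mean is $O(d^{-\beta_0}\tau^2)$, and each of these variables depends on only boundedly many others. By Chebyshev's inequality, the required bound fails near a given disc of radius $\eta$ with probability $O(d^{\beta_0}\tau^2/\eta^2)$. A union bound over $O(\eta^{-2})$ discs gives (b).

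(c) Otherwise some disc of radius $\tau$ contains $\nu_0$ twins at mutual distances at least $100\rho$. Round them to a $\rho$-net and use independent models on discs of radius $20\rho$. By (a), the probability is $O\bigl(d\,(d^{2\ep-\beta_0})^{\nu_0}\bigr)$. Take $\nu_0=\lceil4/\beta_0\rceil$.
\end{proof}

\subsection{The first iterates of the critical points}
A \emph{chain} of length $n$ is a sequence $z_0,\dots,z_n$ in which $z_0$ is critical, $z_1=f(z_0)$, and for $j\ge1$ either $z_{j+1}=f(z_j)$, or $z_j\in\NN$ and $z_{j+1}=f(c)$ for a critical point $c\in B(z_j,\tau)$. Put $A_0=\lceil2/\beta_0\rceil$. This number does not depend on $N_0$.

\begin{lem}\label{l:chain}
With high probability the following hold.
\begin{enumerate}
\item[(a)] In a chain of length $n\le N_0$, at most $A_0$ of the points $z_1,\dots,z_n$ lie in $\NN$.
\item[(b)] For each critical point $c$, the points $f(c),\dots,f^{N_0}(c)$ are at distance at least $d^{-3}$ from the critical set, and at most one of them is within $\tau$ of $c$.
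\end{enumerate}
\end{lem}

\begin{proof}
A \emph{loose chain} is defined like a chain, but the passage to a nearby critical point is allowed at every step. It is specified by a point of a fixed $\tau$-net near $z_0$, and by at most $N_0$ choices among $d^{6\ep}$ possibilities. So there are at most $d^{1+C\ep}$ specifications. We estimate probabilities for one at a time.

Put $R_k=10^{N_0+4-k}\tau$. The \emph{first return} is the least $k$ such that $|z_k-z_j|\le R_k$ for some $j<k$. A \emph{second return} is a later index $i$ such that $|z_i-z_l|\le R_0$ for some $l<i$.

Before the first return we follow the loose chain with models. At step $i$ we reveal the noise in the disc of radius $1000\tau$ about the net point nearest to $z_i$. These discs are disjoint, so each model is independent of what was revealed before. We call such a step \emph{fresh}. A fresh step has two properties.
\begin{enumerate}
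\item[(F1)] Given the past, $z_i\in\NN\cup\NN_0$ has probability $O(d^{-\beta_0})$, for $i\ge1$.
\item[(F2)] Given the past, and given the new model up to postcomposition with rotations, $z_{i+1}$ is uniformly distributed on the sphere.
\end{enumerate}

Suppose that there is no return. By (F1), more than $A_0$ visits to $\NN$ have probability $O(d^{-2})$. At a fresh step $i\ge1$, a critical point within $d^{-3}$ of $z_i$ has probability $O(d^{-5})$, by rotation invariance. So (a) and (b) hold with high probability for chains without a return.

Now fix the indices $j<k$ of the first return. At step $j$ we reveal a disc of radius $4R_k$ instead, so that the model at $z_j$ is also valid near $z_k$. This disc is disjoint from those of all other steps before $k$, and from those of the steps after $k$ that precede any second return. By (F2) at step $k-1$, the return has probability $O(\tau^2)$. Thus the expected number of loose chains with a return is at most $d^{C\ep}$. We show that each of the following further events costs a factor $d^{C\ep-\beta_0}$, so that with high probability none occurs.

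\emph{Some $z_i$ with $i\ge1$ lies in $\NN\setminus\NN_0$.} The law of $f$ is invariant under conjugation by rotations, so we may take the poles to be random and independent of $f$. Loose chains and their returns do not depend on the poles. Apply \eqref{e:axis}.

\emph{Some $z_i$ with $1\le i<k$ lies in $\NN_0$.} This event depends on the model at $z_i$ only up to rotation. Combine (F1) and (F2).

\emph{The point $z_k$ lies in $\NN_0$.} Given the model at $z_j$ up to rotation, and everything else that precedes the rotation of step $k-1$, the point $z_k$ is uniform. By Lemma~\ref{l:rare}(a), the expected area of $\NN_0\cap B(z_j,R_k)$ is $O(d^{-\beta_0}\tau^2)$.

Once these events are excluded, a chain with a return has none of $z_1,\dots,z_k$ in $\NN$. So $z_{j+1}=f(z_j)$ and $z_{k+1}=f(z_k)$, and we may assume this in the last two cases.

\emph{The index $k+1$ is a second return, to $z_l$.} Then $|f(z_k)-f(z_j)|=|z_l-z_{j+1}|+O(\tau)$. If $z_k$ occurs on the right, replace it by $z_j$, at the cost of $O(\tau)$. The right side is then known before the rotation of step $k-1$ is drawn. So $z_k$ must lie in the preimage of an annulus of width $O(\tau)$ about $f(z_j)$. This preimage depends on the model at $z_j$ only up to rotation, and \eqref{e:thin} applies.

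\emph{A later visit to $\NN$, or a later second return.} Until a second return, the steps after $k$ are fresh. Apply (F1) or (F2).

Hence with high probability a chain with a return has no visit to $\NN$ and no second return. This gives (a). It also gives (b), since a point within $d^{-3}$ of the critical set lies in $\NN$, and two points within $\tau$ of $z_0$ produce two returns.
\end{proof}

We call $f$ \emph{regular} if it satisfies Lemma~\ref{l:geom}, Lemma~\ref{l:rare}(b),(c) and Lemma~\ref{l:chain}.

\subsection{Pullbacks}
In this subsection $f$ is regular. Write $z_i=f^i(z)$, and let $U_m(z)$ be the component of $f^{-m}(B(z_m,\eta))$ that contains $z$. By Lemma~\ref{l:geom}(b), $\diam U_1(z)\le d^{-1/2}$. Hence $U_{m+1}(z)\subset U_m(z)$, and we may change the center at the cost of one step:
\begin{equation}\label{e:center}
U_{m+1}(z)\subset U_m(z')\qquad\text{for all }z'\in U_{m+1}(z).
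\end{equation}
Let $q_i(z)$ be the degree of $f^i$ on $U_i(z)$.

Along the orbit of $z$, we say that the time $j$ \emph{shadows} the time $i>j$ if $U_{i-j}(z_j)$ contains a critical point. In that case $z_j\in\NN$, and $j$ also shadows all times between $j$ and $i$. Let $\kappa_i(z)$ be the number of $j\in[0,i)$ that shadow $i$. The time $i$ is \emph{free} if $\kappa_i(z)=0$, and then $q_i(z)=1$. It is \emph{dirty} if it is not free or if $z_i\in\NN$. A time that is not dirty is followed by a free time.

\begin{lem}\label{l:early}
There are constants $A$ and $L_0$ with the following properties. For each critical value, at most $A$ of the times $0,\dots,N_0-1$ are dirty. For each critical point $c$, the set $U_{L_0}(c)$ contains no other critical point.
\end{lem}

\begin{proof}
Let $v$ be a critical value. We claim that
\begin{equation}\label{e:early}
\diam U_m(v_j)\le d^{C-m/C}\qquad\text{if }j+m<N_0 .
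\end{equation}
If $v_l\notin\NN$, the inverse branch of $f$ from $v_{l+1}$ to $v_l$ is univalent on $B(v_{l+1},\eta)$. On the disc of half the radius it contracts by $d^{-1/4}$. Among the times $j,\dots,j+m-1$ there are $r\ge(m-A_0)/(A_0+1)$ consecutive ones of this kind. After pulling back through them the diameter is at most $d^{-r/4}$. By Lemma~\ref{l:chain}(b), each of the at most $A_0$ earlier times in $\NN$ multiplies a diameter smaller than $d^{-C}$ by at most $d^C$. This proves \eqref{e:early}.

If $j$ shadows $j+m$, then $\diam U_m(v_j)\ge d^{-3}$, so $m$ is bounded. Each dirty time is a visit to $\NN$ or is shadowed by one. This gives $A$. The second claim follows from \eqref{e:early} with $j=0$, because $f$ is a nondegenerate fold on $B(c,d^{-C})$.
\end{proof}

Put $L_1=(A_0+2)L_0+1$ and $\alpha=\min(10^{-3},1/(40L_1))$. We consider the following hypothesis.
\begin{enumerate}
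\item[$H(n)$:] For every critical value and every $m\le n$, at most $A+\alpha m$ of the times $0,\dots,m$ are dirty.
\end{enumerate}

\begin{lem}\label{l:exp}
There are constants $q$ and $\beta_1>0$ such that $H(n)$ implies the following.
\begin{enumerate}
\item[(a)] If $k\le n$ is free for a critical value $v$, then $|Df^j(v)|\ge d^{j/5-3A}$ for all $j\le k$.
\item[(b)] For every $z$ and $m\le n$, we have $q_i(z)\le q$ for all but at most $m/10$ of the times $i\le m$.
\item[(c)] $\diam U_m(z)\le d^{-\beta_1m}$ for every $z$ and $1\le m\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) From one free time to the next, the derivative grows by at least $d^{1/4}$, by the Schwarz lemma. Let $k'$ be the first free time with $k'\ge j$. Then $k'-j\le A+\alpha k'$. Since $|Df|\le d^2$,
\[
\log_d|Df^j(v)|\ge\tfrac14(k'-A-\alpha k')-2(A+\alpha k')\ge j/5-3A .
\]

(b) Put $N=\lceil(A+1)/\alpha\rceil$. We first show that $\kappa_t(z)>N$ for at most $4\alpha m$ times $t\le m$.

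If $j$ shadows some time up to $m$, let $e(j)\le m$ be the last such time, and put $l(j)=e(j)-j$. Choose a critical point in $U_{l(j)}(z_j)$, and call its value $v^j$. By \eqref{e:center}:
\begin{equation}\label{e:inherit}
\text{if $j<j'<i<e(j)$ and $j'$ shadows $i+1$, then $i-j-1$ is not free for $v^j$.}
\end{equation}
Call $j$ \emph{leading} if it is the first time that shadows some $t\le m$, and \emph{long} if $l(j)>N$.

Suppose that $\kappa_t(z)>N$. The first time $j$ that shadows $t$ is leading and long, and some $j'\in(j,t-1)$ also shadows $t$. By \eqref{e:inherit}, $t-j-2$ is not free for $v^j$. So each long leading $j$ accounts for at most $A+\alpha l(j)\le2\alpha l(j)$ such times $t$.

If $j<j'$ are both leading, then $e(j')>e(j)$, so $j'$ shadows all times in $(j',e(j)]$. If $j$ is long, \eqref{e:inherit} gives $e(j)-j'\le A+1+\alpha l(j)\le l(j)/2$. Hence the intervals $[j,j+l(j)/2)$, for long leading $j$, are disjoint. Their lengths $l(j)/2$ add up to at most $m$, which proves the bound $4\alpha m$.

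The pullbacks need not be simply connected, so we still have to pass from $\kappa$ to the degree. Let $i\ge1$. We claim that there is $a\ge0$ with $i-L_1\le a<i$ such that no pullback of $B(z_a,\tau/2)$ along the orbit contains two critical points.

Start with $a_0=i-1$. If $a_r$ fails, there is $a_{r+1}<a_r$ at which the pullback contains two critical points. Let $c_{r+1}$ be one of them. By \eqref{e:center} and Lemma~\ref{l:early}, $a_r-a_{r+1}\le L_0$. After $a_r-a_{r+1}$ iterates, $c_{r+1}$ arrives in $B(z_{a_r},\tau/2)$. If $r\ge1$, the point of arrival is within $\tau$ of the pair found at time $a_r$. So it lies in $\NN$, and a chain may continue with $f(c_r)$. Thus $A_0+2$ failures would contradict Lemma~\ref{l:chain}(a). This proves the claim.

For this $a$ all the pullbacks of $B(z_a,\tau/2)$ are discs, and $f^a$ has degree at most $2^{\kappa_a(z)}$ on the one that contains $U_i(z)$. So $q_i(z)\le\nu^{L_1}2^{\kappa_a(z)}$. We obtain (b) with $q=\nu^{L_1}2^N$, since $4\alpha L_1\le1/10$.

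(c) If $q_i(z)\le q$, Lemma~\ref{l:area} gives
\[
\area U_{i+1}(z)\le d^{-1/(2q)}\area U_i(z),\qquad \diam U_{i+1}(z)\le C(\area U_i(z))^{1/2}.
\]
For $m\ge10$ there is such an $i$ in $[m/2,m)$, and at least $2m/5$ such times precede it. For smaller $m$ use $\diam U_1(z)\le d^{-1/2}$.
\end{proof}

\begin{lem}\label{l:ld}
Call the time $i$ \emph{suspect} for $z$ if it is not free or if $z_i\in\NN(2)$. There is a constant $\beta_2>0$ such that, under $H(m)$ with $m\ge1$, the set of points for which at least $\alpha m/10$ of the times $0,\dots,m$ are suspect has area at most $d^{-\beta_2m}$.
\end{lem}

\begin{proof}
Call $i$ \emph{costly} if $q_i(z)\le q$ and either $z_i\in\NN(2)$ or some $j<i$ shadows $i+1$. Consider a maximal interval of $L$ suspect times in $[0,m]$. Its first time $a$ is free, hence costly. Since $f^a$ is univalent on $U_a(z)$, Lemma~\ref{l:exp}(b) applied to $z_a$ shows that $q_i(z)\le q$ for at least half of the times $i$ in the interval. If such an $i$ is neither costly nor the last, then $i+1$ is free and suspect, hence costly. So the interval contains at least $L/8$ costly times.

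Each point under consideration therefore has a set $I\subset[0,m]$ of at least $\alpha m/160$ costly times, no two of them consecutive. There are at most $2^{m+1}$ choices of $I$. Fix one, let $Y$ be the set of points for which all times in $I$ are costly, and put $\Omega_i=\bigcup_{z\in Y}U_i(z)$. These sets decrease and contain $Y$. It suffices to prove that $\area\Omega_{i+2}\le d^{-\beta}\area\Omega_i$ for $i\in I$, with an absolute $\beta>0$.

Fix an $\eta/10$-net of the sphere. For $z\in Y$ choose a net point $y$ within $\eta/10$ of $z_i$, and let $V$ be the component of $f^{-i}(B(y,\eta/2))$ that contains $z$. Then $U_{i+1}(z)\subset V\subset U_i(z)$, so $f^i$ has degree at most $q$ on $V$. The distinct sets $V$ have bounded overlap.

Since $i$ is costly, $f^i(U_{i+2}(z))$ lies in $\NN(10)$, or within $\tau$ of one of the at most $2q$ critical values of $f^i|_V$. It also lies in $B(y,\eta/4)$. By Lemma~\ref{l:rare}(b), these sets occupy a fraction $O(d^{-\beta_0/2})$ of $B(y,\eta/2)$. Apply Lemma~\ref{l:area} to each $V$ and sum.
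\end{proof}

\section{The parameter space}\label{s:par}

Let $(P_1,Q_1)$ be an independent copy of $(P,Q)$, and put
\[
f_t=\frac{P+tP_1}{Q+tQ_1},\qquad |t|<1 .
\]
Each $f_t$ has the same law as $f$. So we may estimate probabilities by choosing $t$ uniformly in the unit disc. We discard the unlikely event that $\|(P_1,Q_1)\|$ exceeds $\log d$ somewhere.

Fix a parameter at which $f=f_t$ is regular. The derivative $\dot f$ with respect to $t$ satisfies $|\dot f|\le d^2$. A critical point $c$ with value $v$ moves holomorphically, and the velocity of $v_j$ is $Df^j(v)T_j$, where
\[
T_j=\dot f(c)+\sum_{i=0}^{j-1}\bigl(Df^{i+1}(v)\bigr)^{-1}\dot f(v_i).
\]
Put $j_0=15A+70$. We call $t$ \emph{good} if $f_t$ is regular and $|T_{j_0}|\ge d^{-6}$ for all critical points.

\begin{lem}\label{l:good}
Each $t$ is good with high probability, uniformly in $t$.
\end{lem}

\begin{proof}
Condition on $(P+tP_1,Q+tQ_1)$, and assume that $f_t$ is regular. The pair $(P_1,Q_1)$ is then Gaussian, with covariance $(1+|t|^2)^{-1}$ times the identity, and $T_{j_0}$ is a linear functional of it. We bound the norm of this functional from below.

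Rotate $c$ to $0$. At most one of the points $v_0,\dots,v_{j_0-1}$ is within $\tau$ of $c$. If there is one, call it $w$ and put $S(z)=z-w$. Otherwise put $S(z)=1$. Take for $(P_1,Q_1)$ the product of $S$ with a unit vector orthogonal to the value of $(P+tP_1,Q+tQ_1)$ at $c$. This direction has norm at most $1$. By Lemma~\ref{l:chain}(b), it gives $|\dot f(c)|\ge2d^{-4}$. At each $v_i$ with $i<j_0$, the vector $\dot f$ is zero or smaller than any power of $d$, while the derivatives $Df^{i+1}(v)$ are at least $d^{-C}$.

So the functional has norm at least $d^{-4}$, and $|T_{j_0}|<d^{-6}$ has conditional probability $O(d^{-4})$. There are $2d-2$ critical points.
\end{proof}

\begin{lem}\label{l:disc}
There is a constant $C_1$ with the following property. Let $t_0$ be good, let $f_{t_0}$ satisfy $H(k)$, and let $k\ge j_0$ be free for a critical value $v$. Then there is a disc about $t_0$, of radius at most $d^{-k/5}$, on which $t\mapsto v_k(t)$ is univalent with distortion at most $2$. Its image contains $B(v_k,d^{-C_1})$.
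\end{lem}

\begin{proof}
Put $\Delta_j=|Df_{t_0}^j(v)|$. Lemma~\ref{l:exp}(a) gives $\sum_{j\le k}\Delta_j^{-1}\le d^{3A+1}$ and $|T_k-T_{j_0}|\le d^{-10}$. So $|v_k'(t_0)|\ge d^{-7}\Delta_k$.

Let $g_j:B(v_k,\eta)\to U_{k-j}(v_j)$ be the inverse branch of $f_{t_0}^{k-j}$. By Koebe's theorem, $|Dg_j|$ is comparable to $\Delta_j/\Delta_k$ on $B(v_k,\eta/2)$. Let $|t-t_0|\le r=d^{-C'}/\Delta_k$, with a large absolute $C'$. Both $f_t$ and its critical points are within $d^Cr$ of those at $t_0$.

By induction on $j$ we can write $v_j(t)=g_j(y_j)$, with
\[
|y_0-v_k|\le d^Cr\Delta_k,\qquad |y_j-y_{j-1}|\le d^Cr\Delta_k/\Delta_j .
\]
Indeed, $v_j(t)$ is within $d^Cr$ of $g_j(y_{j-1})$, and these bounds add up to less than $\eta/4$. In particular $v_k(t)=y_k$ stays in $B(v_k,\eta)$. By Cauchy's estimate, $|v_k''|=O(r^{-2})$ on the disc of radius $r/2$. So $v_k'$ is almost constant on the disc of radius $d^{-2C'-8}/\Delta_k$, and this disc has the required properties.
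\end{proof}

\begin{prop}\label{p:typical}
With high probability, $f$ is regular and satisfies $H(n)$ for all $n$, and all its critical orbits are dense in $\Ch$.
\end{prop}

\begin{proof}
Let $k\ge N_0/2$ be a free time for a critical value, and put $m=\lfloor k/20\rfloor$. Say that $k$ \emph{fails} if more than $\alpha m/4$ of the times in the window $[k,k+m]$ are dirty.

If $f$ is regular and no time $k<n$ fails, then $H(n)$ holds. Indeed, Lemma~\ref{l:early} covers the times less than $N_0$ and gives a free time in $[N_0/2,N_0)$. Start a window there, and start each later window at the last free time of the previous one. This time lies in the second half of the previous window. So the windows needed to reach a time $n'\le n$ have total length at most $3n'$, and they contain at most $3\alpha n'/4$ dirty times.

It is therefore enough to bound the following sets. Let $F_k$ consist of the pairs $(t,c)$ such that $t$ is good, $f_t$ satisfies $H(k)$, $c$ is a critical point, and $k$ fails for $f_t(c)$. We measure $F_k$ by the area in $t$, on the $(2d-2)$-sheeted surface of such pairs.

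Let $(t_0,c)\in F_k$, and let $(t,c(t))\in F_k$ lie over the disc of Lemma~\ref{l:disc}. Put $z=v_k(t)$. Since $k$ is free, more than $\alpha m/4$ of the times $0,\dots,m$ are dirty for $z$ under $f_t$. The first $m+1$ iterates of $f_t$ and $f_{t_0}$, and the critical points of these two maps, differ by at most $d^{C+2m-k/5}\le d^{-k/20}$.

If the time $i$ is dirty for $z$ under $f_t$, then $i$ or $i-1$ is suspect for $z$ under $f_{t_0}$. This is clear for a visit to $\NN$. If $j$ shadows $i$ under $f_t$, then the pullback of $B(z_i,2\eta)$ to time $j$ under $f_{t_0}$ contains a critical point. So either $j=i-1$ and $z_j\in\NN(2)$, or $j$ shadows $i-1$.

Thus $z$ belongs to the set of Lemma~\ref{l:ld} for $f_{t_0}$. By Lemma~\ref{l:disc}, $F_k$ occupies at most a fraction $Cd^{2C_1-\beta_2m}$ of the disc. Vitali's covering lemma gives $\area F_k\le d^{C-\beta_2\lfloor k/20\rfloor}$. If $N_0$ is large, the sum over $k\ge N_0/2$ is at most $1/d$. With Lemma~\ref{l:good}, this proves the first assertion.

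Now assume that $t_0$ is good and that $H(n)$ holds for all $n$. By Lemma~\ref{l:exp}(c), the iterates of $f_{t_0}$ are nowhere equicontinuous, so its Julia set is $\Ch$. Let $O$ be a nonempty open set and $v$ a critical value. Take free times $k\to\infty$ along which $v_k$ converges to a point $w$. Some small disc in $B(w,d^{-C_1}/2)$ is mapped compactly into $O$ by an iterate of $f_{t_0}$. By Lemma~\ref{l:disc}, a definite fraction of arbitrarily small discs about $t_0$ consists of parameters for which the orbit of $v(t)$ meets $O$. By Lebesgue's density theorem, the pairs $(t,c)$ under consideration whose orbit avoids $O$ form a null set. Let $O$ run through a countable base.
\end{proof}

Two more conditions hold almost surely. First, there is no nontrivial relation $f^i(c)=f^j(c')$ between critical orbits, since each such relation defines a proper subvariety of $\mathrm{Rat}_d$. Second, no two points among the postcritical points and the fixed points lie on a common meridian. We call $f$ \emph{typical} if it satisfies these conditions and Proposition~\ref{p:typical}. From now on $f$ is typical, and there is no more randomness.

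\section{Construction of the semi-conjugacy}\label{s:semi}

\subsection{Legs and edges}
Lemma~\ref{l:rare}(c) has the following consequence.
\begin{equation}\label{e:gap}
\parbox{0.85\textwidth}{For each $L$ and each point $z$ there is $r\in[2L\rho,C_L\rho]$ such that no twin has its distance from $z$ in $[r-L\rho,r+L\rho]$.}
\end{equation}
In particular, a sequence of twins with steps at most $L\rho$ has diameter at most $C_L\rho$.

\begin{lem}\label{l:lane}
Every component of the preimage of a lane has diameter at most $C\rho$. If it contains more than one critical point, all of them are twins. Moreover, $f$ has a fixed point $o$ within $2\rho$ of the south pole.
\end{lem}

\begin{proof}
A lane is uniformly bi-Lipschitz to a convex set. Join a base point of the lane to the critical values in it by disjoint arcs of length at most $10$. The preimage of this star within a given component is connected, and each lift of an arc has diameter at most $\rho$. So if the component has several critical points, they are connected by steps of length at most $2\rho$. They are twins, and \eqref{e:gap} applies. Every point of the component is within $\rho$ of a preimage of the base point. This proves the first two claims.

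By Lemma~\ref{l:geom}(c), the south pole has a preimage within $\rho$ of itself. The corresponding component of the preimage of the $\eta$-disc about the pole has diameter at most $d^{-1/2}$. It is compactly contained in that disc, so it contains a fixed point by the argument principle.
\end{proof}

The point $o$ lies in every lane and is not postcritical. The $d$ points of $f^{-1}(o)$ are called \emph{vertices}.

A \emph{leg} from a point $x\ne o$ is a path from $x$ to $o$ that lies in some lane and does not come back to $x$. An \emph{admissible homotopy} is a homotopy through legs from $x$. Any two legs from $x$ are admissibly homotopic. Within one lane this is the usual fact for paths issuing from the puncture of a punctured disc, and the lanes that contain $x$ form a connected family.

Let $X_n=\{f^j(c):c\text{ critical},\ 1\le j\le n\}$. An \emph{admissible disc} marked by $X_n$ is a closed Jordan disc $D$, with $o$ in its interior and $X_n\subset\partial D$, together with a leg $L(x)\subset\{x\}\cup\operatorname{int}D$ from each $x\in D\setminus\{o\}$. Such discs exist: thicken the union of the meridian segments from the south pole to $o$ and to the points of $X_n$.

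The set $f^{-1}(D)$ consists of $d$ discs, one around each vertex, which touch at the critical points. It is connected, because its complement is a union of disjoint open discs. For a critical point $c$, the two lifts of $L(f(c))$ from $c$ form an \emph{edge} $e_c$ between two vertices, of diameter at most $C\rho$. We obtain a connected graph $G(D)$ with $d$ vertices and $2d-2$ edges.

If $c$ is not a twin, the ends of $e_c$ do not depend on $D$. Indeed, by Lemma~\ref{l:lane}, every admissible homotopy of legs from $f(c)$ lifts from $c$.

\begin{lem}\label{l:local}
For each $L$ and each admissible disc $D$, two vertices at distance at most $L\rho$ are joined in $G(D)$ by a path of diameter at most $C_L\rho$.
\end{lem}

\begin{proof}
First use the legs in the star formed by the meridian segments from the south pole to $o$ and to the critical values. Each point outside this star is joined to the north pole by a meridian segment that avoids it. So the components of the preimage of its complement have diameter at most $2\rho$. By following their boundaries, any path between vertices can be replaced by a path of edges within $C\rho$ of it.

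For a general $D$, use \eqref{e:gap} to surround the two vertices by a circle of radius $O(\rho)$ with a wide collar free of twins. By the first case, all vertices within one edge diameter of the circle are connected by edges in the collar. These edges have the same ends in $G(D)$. Since $G(D)$ is connected, each of the two given vertices is joined, inside the circle, to one of these vertices.
\end{proof}

\subsection{Spanning trees}
Let $E$ be the set of critical points within $C_*\rho$ of a twin. We take $C_*$ so large that, by Lemma~\ref{l:local}, all the vertices within one edge diameter of a given twin are connected in every $G(D)$ by edges $e_c$ with $c\in E$.

The connected components of the graph formed by all the vertices and by these edges are called \emph{blocks}. As sets of vertices they do not depend on $D$, and neither does the block to which a point $c\in E$ belongs. By \eqref{e:gap}, each block has diameter at most $C\rho$. Contracting the blocks gives a connected graph $\overline G$, which is independent of $D$.

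\begin{lem}\label{l:tree}
The graph $\overline G$ has a spanning tree in which the path from any block to the block of $o$ lies within $\eta/3$ of a meridian.
\end{lem}

\begin{proof}
Take $b=\lceil d^{1/4}\rceil$ equally spaced meridians. On each, consider the segment that runs from distance $b\tau$ of the north pole down to the south pole. By Lemma~\ref{l:local} and loop erasure, there is a simple path in $\overline G$ that follows this segment in order, within $C\rho$, and ends at the block of $o$. Call these paths \emph{columns}, and number them. Two columns can meet only within $2b\tau$ of the south pole.

We assign a parent to each block other than that of $o$. If the block lies on a column, its parent is its successor on the first column that contains it. Otherwise its parent is a neighbor that is closer, in the graph metric, to the union of the columns. This defines a spanning tree.

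Each block is within $Cb\tau$ of a column. By Lemma~\ref{l:local} and Lemma~\ref{l:geom}(d), it reaches a column in at most $C(b\tau/\rho)d^{5\ep}$ steps. This part of its path has diameter at most $d^{C\ep-1/4}$. The path then follows the column. It can change columns only within $2b\tau$ of the south pole, and after that it stays within $3b\tau$ of that pole.
\end{proof}

Fix this tree. Extend it to a spanning tree of $G(D)$ by choosing a spanning tree inside each block, using a fixed rule that depends only on the ends of the edges of that block. The path from a vertex to $o$ in the resulting tree is its \emph{route}. Each route lies within $\eta/2$ of a meridian that does not depend on $D$.

Color the $d-1$ critical points of the spanning tree \emph{white}, and the other $d-1$ \emph{black}. Thicken $f^{-1}(D)$ slightly at the white critical points and cut it apart at the black ones. The result is a Jordan disc $D^*$. If $D$ is marked by $X_n$, then $D^*$ is an admissible disc marked by $X_{n-1}$. The leg $L^*(x)$ from a marked point is the lift of $L(f(x))$ from $x$, followed by the route of the vertex at which this lift ends. Legs from other points are obtained in the same way, after a small adjustment.

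\subsection{The iteration forgets its initial condition}

\begin{prop}\label{p:stable}
For every $k\ge1$ there is $n(k)$ with the following property. Let $n\ge n(k)$, let $D_0,D_0'$ be admissible discs marked by $X_{n+k}$, and put $D_{i+1}=D_i^*$ and $D'_{i+1}=(D_i')^*$. Then for each $x\in X_k$, the legs of $D_n$ and $D_n'$ from $x$ are joined by an admissible homotopy that avoids $X_k\setminus\{x\}$.
\end{prop}

\begin{proof}
At level $i$ the marked set is $X_{n+k-i}$. For each marked point $x$ we construct an admissible homotopy $H_i(x)$ between its two legs. At level $0$ the choice is arbitrary.

An \emph{obstruction} of level $i$ is an initial segment of a path of some $H_i(x)$ that ends at a marked point other than $x$. A \emph{link} of level $i$ is a path whose ends are marked or critical, and whose image is an obstruction of level $i-1$. A link has diameter at most $C\rho$. The images of its ends are distinct and aligned.

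\emph{Construction of $H_i$.} Let $c$ be a critical point. Suppose that no link starts at $c$ and ends at a critical point. Then $H_{i-1}(f(c))$ has two lifts from $c$. Together they form a homotopy, with fixed ends, between the two versions of $e_c$. This is always the case if $c$ is not a twin. Call a block \emph{unstable} if it is not the case for one of its critical points.

The two routes of a vertex pass through the same blocks and the same connecting edges, and they use the same edges inside stable blocks. We join them by a \emph{route homotopy}. It consists of the homotopies of these edges and, at each unstable block, of an arbitrary homotopy inside a disc of radius $C\rho$ around the block.

Now let $x$ be marked. If no link starts at $x$ and ends at a critical point, then $H_{i-1}(f(x))$ lifts from $x$. Suppose in addition that the route homotopy of the vertex where this lift ends avoids $x$. Then the concatenation of the two homotopies is admissible, and we take it as $H_i(x)$. In all other cases we choose any admissible homotopy.

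\emph{Descent.} Let $\lambda$ be an obstruction of level $i\ge1$ from $x$ to $y$. We claim that one of the following holds.
\begin{enumerate}
\item[(I)] The path $\lambda$ is itself a link.
\item[(II)] A link joins a point $u\in\{x,y\}$ to a critical point.
\item[(III)] A link joins two critical points that are within $\tau$ of a point $u\in\{x,y\}$.
\end{enumerate}
Observe that a marked point $u$ on a route homotopy lies on the homotopy of an edge, which gives (II), or in the disc of an unstable block, which gives (III). If $H_i(x)$ was chosen arbitrarily, then either (II) holds with $u=x$, or the observation applies to $x$. Otherwise, either $\lambda$ ends within the lifted part of $H_i(x)$, which gives (I), or the observation applies to $y$. This proves the claim.

In each case the image of the link is an obstruction of level $i-1$. So an obstruction of level $n$ starts a descent of $n$ steps. We show that the length of such a descent is bounded in terms of $k$.

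Suppose that the first $m$ steps have type (I). Then $y\in U_{m-1}(x)$. Since $x$ and $y$ are distinct points of $X_k$, Lemma~\ref{l:exp}(c) bounds $m$ in terms of $k$.

In a step of type (II) or (III), call $u$ the \emph{carrier}. It lies in $\NN$. Write $u=v_a$, where $v$ is a critical value, and call $a$ its \emph{age}. Let $\mu$ be the link of this step, and suppose that exactly $m$ steps of type (I) follow. Then $\mu,f(\mu),\dots,f^m(\mu)$ are all links. So $\mu\subset U_m(w)$ for each end $w$ of $\mu$. In case (III), Lemma~\ref{l:early} gives $m<L_0$. In case (II), the time $a$ shadows the times $a+1,\dots,a+m$ on the orbit of $v$.

The next carrier is an end of $f^{m+1}(\mu)$. It may be $f^{m+1}(u)$, which is possible only in case (II), and then we say that the carrier is \emph{kept}. Otherwise it is $f^{m+1}(c)$ for a critical point $c\in B(u,\tau)$, and this new carrier has age $m$.

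Consider a maximal sequence of kept carriers, starting at age $a$. Let $a'$ be the age of its last member, increased by the corresponding $m$ if the last step has type (II). All times in $[a,a']$ are dirty. Hence $a'-a\le A+\alpha a'$, and so $a'\le2(a+A)$. The next such sequence starts at an age at most
\[
\max\bigl(L_0,\ A+2\alpha(a+A)\bigr)\le\max(L_0,\,3A,\,a/2).
\]
So after a number of steps bounded in terms of $k$, all carriers have age at most $N_1=2(\max(L_0,3A)+A)$.

From then on, the orbit segments that lead to the successive carriers form a chain. This chain visits $\NN$ at least once in every $N_1+1$ steps. We take $N_0\ge(A_0+1)(N_1+1)$. Then Lemma~\ref{l:chain}(a) bounds the length of the chain, and hence the length of the descent.

For large $n$ there is therefore no obstruction of level $n$.
\end{proof}

In particular the graph $G(D_n)$, and hence the coloring, is the same for all initial discs and all $n\ge n(1)$. From now on the colors are these final ones.

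\subsection{The Peano curve}
A \emph{run} of length $n$ is a sequence $D_0,\dots,D_n$ with $D_{i+1}=D_i^*$, where $D_0$ is marked by $X_{2n}$. Parametrize the boundaries positively, by curves $\gamma_i:\T\to\partial D_i$ with
\[
f(\gamma_i(t))=\gamma_{i-1}(dt).
\]
This identity holds away from the small modifications at the critical points. We make the modifications so small that their iterated preimages are disjoint, avoid the marked points, and shrink to points as $n\to\infty$, both in the sphere and in $\T$. We ignore them in what follows.

Let $\theta_i(x)$ be the parameter of a marked point $x$ on $\gamma_i$. Let $\Theta_{c,i}$ be the pair of parameters at which $\gamma_i$ passes the critical point $c$. The two differ by a nonzero multiple of $1/d$.

For $m\le n$, the closures of the components of $f^{-m}(\operatorname{int}D_{n-m})$ and of $f^{-m}(\Ch\setminus D_{n-m})$ are the white and black \emph{tiles} of depth $m$. There are $d^m$ of each color. The points of $f^{-m}(X_m)$ cut $\gamma_n$ into \emph{sides}. Each side belongs to one tile of each color, and each tile has at most $2dm$ sides.

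Every point of a white tile is joined to the point of $f^{-m}(o)$ in that tile by a lift of a leg. By Lemmas~\ref{l:lane} and~\ref{l:exp}(c), white tiles have diameter $O(d^{-\beta_1m})$. The boundary of a black tile consists of at most $2dm$ sides. So for large $m$ it is small, and so is the tile, whose interior contains no vertex. An arc of $\T$ of length $d^{-m}$ meets at most $2dm+1$ sides. Hence there are numbers
\[
\omega_m=O(m\,d^{-\beta_1m}),
\]
independent of the run, that bound the diameters of all tiles of depth $m$ and of the images under $\gamma_n$ of such arcs. The implied constant may depend on $f$.

\begin{prop}\label{p:peano}
There are a H\"older continuous surjection $\gamma:\T\to\Ch$ with $f(\gamma(t))=\gamma(dt)$, pairs $\Theta_c\subset\T$, and a sequence of runs with lengths $n\to\infty$, such that for each fixed $j\ge0$
\[
\gamma_{n-j}\to\gamma\ \text{ uniformly},\qquad \Theta_{c,n-j}\to\Theta_c .
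\]
\end{prop}

\begin{proof}
By the bounds $\omega_m$, the data $(\gamma_n,\theta_n,\Theta_{c,n})$ have convergent subsequences, and the limit curves are H\"older. We claim that any two limits differ by a rotation of $\T$.

Fix $m$ and take two long runs, of lengths $n$ and $n'$. By Proposition~\ref{p:stable}, the legs of $D_{n-m}$ and $D'_{n'-m}$ from the points of $X_m$ define the same generators of $\pi_1(\Ch\setminus X_m,o)$. The relation between these generators determines their cyclic order. So there is a homeomorphism that maps one disc onto the other, fixes $X_m\cup\{o\}$, and acts trivially on this group. It is isotopic to the identity relative to $X_m\cup\{o\}$, by the Dehn--Nielsen--Baer theorem \cite{FM}.

Lift it under $f^m$ to a homeomorphism $h$ that fixes $f^{-m}(X_m\cup\{o\})$. The colors agree, so $h\circ\gamma_n=\gamma'_{n'}\circ\psi$, where $\psi$ is a lift under $t\mapsto d^mt$ of a circle homeomorphism. Such a lift is within $d^{-m}$ of a rotation. The map $\psi$ matches the pairs $\Theta_c$ and the parameters of the points of $X_m$. The map $h$ sends each white tile to a white tile that contains the same point of $f^{-m}(o)$. So it moves the points of $\gamma_n$ by at most $2\omega_m$. Letting $m\to\infty$ proves the claim.

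Choose runs for which the data at level $n-j$ converge for each $j$, to limits $(\gamma^j,\theta^j,\Theta^j_c)$. Then
\[
f(\gamma^j(t))=\gamma^{j+1}(dt),\qquad \theta^{j+1}(f(x))=d\,\theta^j(x).
\]
We may shift the parameter at level $n-j$ by $d^ju$, for any $u\in\T$. This changes the rotation between the limits $j=0$ and $j=1$ by $(d-1)u$, so we can make these two limits equal. The second identity then shows, by induction, that all the limits are equal. Finally, the image of $\gamma$ is closed and contains the postcritical set, so it is $\Ch$.
\end{proof}

\section{Ray equivalence}\label{s:ray}

We recall some terminology from \cite{Ki2,BCO}, in the case we need. A \emph{critical portrait} $\Theta$ is a family of $d-1$ pairs of angles, spanning disjoint chords, each of which is collapsed by $t\mapsto dt$. The chords divide the remaining angles into $d$ classes, each a finite union of intervals of total length $1/d$.

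An \emph{$m$-cylinder} is the set of angles $t$ for which $t,dt,\dots,d^{m-1}t$ lie in prescribed classes. The right and left \emph{itineraries} of $t$ record the classes immediately to the right and to the left of the points $d^jt$. The portrait has \emph{aperiodic kneading} if neither itinerary of any of its angles is periodic. Let $\sim_\Theta$ be the smallest equivalence relation that identifies $s$ and $t$ whenever the right itinerary of $s$ equals the left itinerary of $t$.

Let $\Theta_+$ and $\Theta_-$ consist of the pairs $\Theta_c$ for white and for black $c$, respectively. The pairs are disjoint, since $\gamma(\Theta_c)=\{c\}$. The white pairs $\Theta_{c,n}$ are the ends of disjoint cross-cuts of $D_n$, and the black ones are the ends of disjoint cross-cuts of its complement. So $\Theta_+$ and $\Theta_-$ are critical portraits. There are no critical orbit relations, so the orbit of an angle meets these portraits at most once.

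\begin{prop}\label{p:fibers}
The equivalence relation $\gamma(s)=\gamma(t)$ is generated by $\sim_{\Theta_+}$ and $\sim_{\Theta_-}$.
\end{prop}

\begin{proof}
The white cross-cuts divide $D_n$ into the white tiles of depth one, and $f$ maps each of these onto $D_{n-1}$. By induction, the parameters of the sides of a white tile of depth $m$ form the closure of a set defined like an $m$-cylinder, but using the pairs $\Theta_{c,n-j}$ at step $j$. The same holds for black tiles. The endpoints of the $m$-cylinders of $\Theta_\pm$ arising at different steps are distinct. So by Proposition~\ref{p:peano} these sets converge, as $n\to\infty$, to the closed $m$-cylinders of $\Theta_\pm$.

It follows that $\gamma$ maps each $m$-cylinder to a set of diameter at most $\omega_m$. Hence two angles that share a one-sided itinerary have the same image. In particular $\gamma$ is constant on the classes of $\sim_{\Theta_\pm}$.

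Moreover, two angles that share a one-sided itinerary for $\Theta=\Theta_\pm$ are $\sim_\Theta$-equivalent. This is the definition if the sides are opposite, or if one of the two orbits avoids $\Theta$. If both orbits meet $\Theta$, they meet the same pair at the same time, because the angles have the same image under $\gamma$. They merge at the next step. If in addition the itineraries are taken on the same side, the angles are equal.

Now let $\gamma(s)=\gamma(t)=z$. Fix $m_0$ with $\omega_{m_0}<\eta/4$. By Lemma~\ref{l:exp}(b), there are arbitrarily large $i$ with $q_i(z)\le q$. For such an $i$, let $V$ be the component of $f^{-i}(B(z_i,\eta/2))$ that contains $z$.

A tile of depth $i+m_0$ that meets $V$ lies in $U_i(z)$, and $f^i$ maps it onto a tile of depth $m_0$ for $\gamma_{n-i}$. So at most $l=2qd^{m_0}$ such tiles meet $V$. For large $n$, the points $\gamma_n(s)$ and $\gamma_n(t)$ lie in $V$. The set $V$ remains connected when the finitely many ends of sides are removed. Hence a side containing $s$ is joined to a side containing $t$ by a sequence of at most $l$ tiles, in which consecutive tiles share a side.

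Let $n\to\infty$. We obtain angles $s=t_0,t_1,\dots,t_l=t$ such that any two consecutive ones lie in a closed $(i+m_0)$-cylinder of $\Theta_+$ or of $\Theta_-$. The number $l$ does not depend on $i$. Let $i\to\infty$ along a subsequence on which the angles converge and the signs are constant. In the limit, consecutive angles lie in a common closed cylinder of every depth, so they share a one-sided itinerary. This is the required finite sequence of equivalences.
\end{proof}

\begin{lem}\label{l:dense}
Every angle of $\Theta_\pm$ has a dense orbit in $\T$. In particular both portraits have aperiodic kneading.
\end{lem}

\begin{proof}
Let $Z$ be the closure of the orbit of an angle in $\Theta_c$. The orbit of $c$ is dense, so $\gamma(Z)=\Ch$. Thus $f$ is a factor of multiplication by $d$ on $Z$. The topological entropy of $f$ is at least $\log d$ \cite{MP}. A proper closed invariant subset of $\T$ omits some word of base $d$ digits, and so has smaller entropy. Hence $Z=\T$.

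An angle with an itinerary of period $k$ has its orbit in $k$ closed $m$-cylinders, for every $m$. Such an orbit is not dense.
\end{proof}

We use two known theorems. The first is due to Kiwi \cite{Ki1,Ki2}; it is assembled in this form in \cite[Section 1.2.1]{BCO}.

\begin{thm}[Kiwi]\label{t:kiwi}
Let $\Theta$ be a critical portrait with aperiodic kneading. Then $\sim_\Theta$ is an invariant lamination with finite classes, each pair of $\Theta$ lies in one class, and $\T/{\sim_\Theta}$ is a dendrite. There is a monic polynomial $p$, with connected Julia set and only repelling cycles, whose real lamination is $\sim_\Theta$. The associated monotone map $\pi:J(p)\to\T/{\sim_\Theta}$ is a semi-conjugacy, and $\pi^{-1}(\pi(x))=\{x\}$ for every preperiodic point $x$.
\end{thm}

The map $\pi$ sends the impression of the ray of angle $t$ to the class of $t$. If $J(p)$ is locally connected, two rays land together exactly when their angles are $\sim_\Theta$-equivalent. The second theorem is \cite[Theorem 1.1]{KvS}.

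\begin{thm}[Kozlovski--van Strien]\label{t:kvs}
If a polynomial has a connected Julia set, has no indifferent cycle, and is at most finitely renormalizable, then its Julia set is locally connected.
\end{thm}

\begin{prop}\label{p:poly}
For $\Theta=\Theta_\pm$, the polynomial $p$ of Theorem~\ref{t:kiwi} has a locally connected Julia set.
\end{prop}

\begin{proof}
A renormalization would give a periodic continuum in $J(p)$ that is neither a point nor all of $J(p)$. So by Theorem~\ref{t:kvs} it suffices to show that a periodic continuum $Y\subset J(p)$ with more than one point equals $J(p)$.

If $\pi(Y)$ were a point, it would be a finite periodic class. Its fiber would contain the landing point of a periodic ray, and so would be a single point. Hence $\pi(Y)$ is a nondegenerate continuum.

Choose two points of $\pi(Y)$ represented by angles whose orbits avoid $\Theta$. These angles have different itineraries, so some iterates of them are separated by a chord $\Theta_c$. By connectedness, the corresponding iterate of $\pi(Y)$ contains the class of $\Theta_c$. By Lemma~\ref{l:dense}, the finitely many iterates of $\pi(Y)$ then cover the dendrite.

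The fibers of $\pi$ at periodic points are trivial. So the iterates of $Y$ contain all periodic points of $p$, and they cover $J(p)$. One of them has interior in $J(p)$, and therefore $Y=J(p)$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{p:typical}, $f$ is typical with high probability. Assume that it is. Its critical orbits are dense, and Proposition~\ref{p:peano} provides the curve $\gamma$.

Let $p_1$ be the polynomial given by Theorem~\ref{t:kiwi} for $\Theta_+$. Let $p_2$ be obtained from the polynomial for $\Theta_-$ by conjugating its coefficients. By Proposition~\ref{p:poly}, the filled Julia sets $K_1$ and $K_2$ are dendrites, and
\[
\ell_1(s)=\ell_1(t)\iff s\sim_{\Theta_+}t,\qquad
\ell_2(-s)=\ell_2(-t)\iff s\sim_{\Theta_-}t .
\]
By Proposition~\ref{p:fibers}, the formulas
\[
\phi_1(\ell_1(t))=\gamma(t),\qquad \phi_2(\ell_2(-t))=\gamma(t)
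\]
define maps $\phi_j:K_j\to\Ch$. They are continuous, because the $\ell_j$ are quotient maps. They are surjective, because $\gamma$ is. The identity $f(\gamma(t))=\gamma(dt)$ gives $\phi_j\circ p_j=f\circ\phi_j$. The conformality condition is empty, since the $K_j$ have no interior.

Finally, each point of $K_1\sqcup K_2$ has the form $\ell_1(t)$ or $\ell_2(-t)$. Two such points are ray equivalent exactly when their angles are joined by a finite sequence of equivalences $\sim_{\Theta_+}$ and $\sim_{\Theta_-}$. By Proposition~\ref{p:fibers}, this happens exactly when the angles have the same image under $\gamma$. Thus $\phi_i(z)=\phi_j(w)$ if and only if $z\sim_rw$, and $f$ is a conformal mating of $p_1$ and $p_2$.
\end{proof}

\end{document}
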